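# Complete flat surfaces in the 3-sphere: self-intersections and antipodal points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Euclidean plane has no isometric embedding in the round 3-sphere: every smooth isometric immersion $\mathbb R^2\to S^3$ has a double point. No curvature bound is assumed. We also prove that every complete flat surface in $S^3$ has extrinsic diameter $\pi$, and that it contains a pair of antipodal points if its mean curvature is bounded.

## 1. Introduction

Surfaces are smooth and connected, and $S^3$ is the unit sphere. A surface is *flat* if its Gaussian curvature vanishes. Its *extrinsic diameter* is the supremum of the spherical distances between its points. This paper treats two global questions about complete flat surfaces in $S^3$.

**Does the Euclidean plane embed isometrically in $S^3$?** It embeds in $\mathbb R^3$, and in hyperbolic space as a horosphere. The sphere contains many immersed flat planes. It also contains embedded flat tori and complete embedded flat cylinders, for example Hopf preimages of curves. Embedded flat surfaces were studied by Kitagawa [K2] and by Dadok and Sha [DS]. The case of the plane is a long-standing problem, recorded as open in [CF]. I know of no earlier solution.

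**Theorem A.** *No isometric immersion of the Euclidean plane into $S^3$ is injective. A complete flat surface with an injective isometric immersion into $S^3$ is a cylinder or a torus, and all its asymptotic curves in at least one of the two families are closed.*

**Must the extrinsic diameter be $\pi$?** This was asked for tori in [EKW] and [KU], because a positive answer implies the rigidity of the Clifford tori. It was proved

- for embedded tori in [K2] and [EKW];
- for tori whose mean curvature does not change sign in [KU];
- under a topological condition on the asymptotic curves by Enomoto, Kitagawa and Umehara [EKU];
- for all immersed flat tori in the recent preprint [R].

We remove compactness.

**Theorem B.** *Every complete flat surface immersed in $S^3$ has extrinsic diameter $\pi$. If its mean curvature is bounded, it contains a pair of antipodal points.*

The proof does not use [R]. I claim no novelty for the case of tori, or for the argument of Section 6 in that case. I do not know whether the diameter is always attained when the mean curvature is unbounded.

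**Method.** By Bianchi's construction [B], a complete flat surface has the form $a(s)b(t)^{-1}$ for two curves in the group $S^3$. Double points and antipodal pairs are intersections of the surface $a(s)^{-1}a(s')$ with the surfaces $\pm b(t)^{-1}b(t')$.

By compactness of $S^3$, each curve returns close to itself. If there is no double point, the near-returns of $b$ produce small loops that the first surface cannot cross. These loops trap a near-return of $a$ for all time. A Hopf projection of $a$ then spirals forever with pitch bounded below, which is impossible on a sphere.

The use of Hopf projections of asymptotic curves comes from [K1], and the use of linking numbers in this subject from [K2]. The use of simple loops ("shells") to find antipodal points comes from [KU] and [EKU].

## 2. Set-up

### 2.1 Two curves

Identify $S^3$ with the unit quaternions and $S^2$ with the unit imaginary quaternions. The *velocity* of a curve $c$ in $S^3$ is $u=c^{-1}c'$. Vectors in the plane $\mathbb Cj$ are *horizontal*. For $U\in S^2$ put $c^U=cUc^{-1}$, so that
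$$(c^U)'=2c\,(u\times U)\,c^{-1}.\tag{2.1}$$

We use the following classical fact ([Sa], [Sp, Chapter 7]; see also [LMP, §3]). An isometric immersion $f$ of the Euclidean plane into $S^3$ has global coordinates $(s,t)\in\mathbb R^2$ in which
$$\mathrm I=ds^2+2\cos\omega\,ds\,dt+dt^2,\qquad \mathrm{II}=2\sin\omega\,ds\,dt,\qquad 0<\omega<\pi,\qquad \omega_{st}=0 .$$
The mean curvature is $-\cot\omega$.

Write $\omega=\pi-\alpha_1(s)+\alpha_2(t)$. Let $a,b$ be curves with velocities $e^{i\alpha_1}j$ and $e^{i\alpha_2}j$. The map $a(s)b(t)^{-1}$ has unit normal $a(s)\,i\,b(t)^{-1}$, and differentiation shows that it has the fundamental forms above. So, up to congruence,
$$f(s,t)=a(s)b(t)^{-1}.$$

If some $\alpha_i$ is constant, then $a$ or $b$ is a great circle. In that case $f$ is not injective and its image contains antipodal pairs. Assume from now on that neither is constant.

Since $0<\alpha_1(s)-\alpha_2(t)<\pi$, the intervals $[\sup\alpha_2,\inf\alpha_1]$ and $[\sup\alpha_1,\pi+\inf\alpha_2]$ are nonempty. Let $\theta_0,\theta_1$ be their midpoints, and put
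$$X=e^{i\theta_0}j,\qquad Y=e^{i\theta_1}j,\qquad \beta=\theta_1-\theta_0\in(0,\pi),\qquad Z=\frac{X\times Y}{\sin\beta}.$$
The velocities of $a$ and $b$ lie, respectively, in the sectors
$$\mathcal C=\{\xi X+\eta Y:\xi,\eta\ge0\},\qquad \mathcal C'=\{\xi X-\eta Y:\xi,\eta\ge0\}.$$
If the mean curvature is bounded, they lie in compact subsets of the interiors.

The situation is **symmetric**: we may exchange $a$ and $b$ while replacing $Y,Z,\beta$ by $-Y,-Z,\pi-\beta$. Every definition and lemma below has a symmetric version.

For nonnegative parameters put
$$A(s,s')=a(s)^{-1}a(s'),\qquad B(t,t')=b(t)^{-1}b(t').$$
We also write $A,B$ for the images, and $A_T=A([T,\infty)^2)$. These sets are invariant under inversion. If $u$ is the velocity of $a$, then
$$\partial_{s'}A=A\,u(s'),\qquad \partial_sA=-u(s)A.\tag{2.2}$$
Moreover
$$|f(s,t)\mp f(s',t')|=|A(s,s')\mp B(t,t')|.\tag{2.3}$$

A *limit curve* of $a$ is a locally uniform limit $c:\mathbb R\to S^3$ of curves $a(s_n+\cdot)$ with $s_n\to\infty$. Every such sequence has a convergent subsequence. The velocity of $c$ is the weak-$*$ limit of the velocities. It therefore has norm at most $1$ and equals $\xi X+\eta Y$ with $\xi,\eta\ge0$ and $\xi+\eta\ge1$. Limit curves of $b$ have velocity $\xi X-\eta Y$ with the same bounds.

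### 2.2 Two regions in $S^3$

Put
$$\Phi(g)=\langle X,gYg^{-1}\rangle-\cos\beta,\qquad \Phi^*(g)=\Phi(g^{-1}),$$
$$\mathcal T=\{\Phi\ge0,\ \Phi^*\ge0\},\qquad \mathcal S=\{\Phi\le0,\ \Phi^*\le0\}.$$
Let $\mathcal T^\circ,\mathcal S^\circ$ be the sets given by the strict inequalities. The symmetry exchanges $\mathcal T$ and $\mathcal S$.

On the hemisphere $g_0=\operatorname{Re}g>0$ we use coordinates $(p,q,k)$ defined by
$$g=g_0\,(1+pX+qY+k\,X\times Y).$$
In these coordinates inversion is multiplication by $-1$. The formula for a quaternionic rotation gives
$$\Phi=2g_0^2\sin^2\beta\,(pq-k^2\cos\beta-k),\qquad \Phi^*=2g_0^2\sin^2\beta\,(pq-k^2\cos\beta+k).\tag{2.4}$$
The $p$-axis and the $q$-axis lie in $\mathcal T\cap\mathcal S$.

For $\delta<1/2$ let $N_\delta=\{|p|,|q|,|k|<\delta\}$. In this box $\mathcal S^\circ$ is given by $pq<k^2\cos\beta-|k|$. Shrinking $k$ to $0$ shows that $\mathcal S^\circ\cap N_\delta$ has two path components. One has $p>0>q$, the other has $p<0<q$, and inversion exchanges them. Likewise $\mathcal T^\circ\cap N_\delta$ has two path components, with $p,q>0$ and $p,q<0$.

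### 2.3 Short arcs

Let $c$ be a Lipschitz curve with horizontal velocity $\xi X+\eta Y$ of norm at most $1$, where $\xi,\eta$ may have either sign. Put $\nu=c^Z$. For horizontal $U$, the derivative $(c^U)'$ is a multiple of $\nu$. In particular
$$(c^X)'=-2\eta\sin\beta\;\nu,\qquad (c^Y)'=2\xi\sin\beta\;\nu .$$
For horizontal $U_1,U_2$ and $v<v'$ we have
$$\langle c^{U_1}(v),c^{U_2}(v')\rangle-\langle U_1,U_2\rangle=-\iint_{v<x<x'<v'}\langle (c^{U_1})'(x),(c^{U_2})'(x')\rangle\,dx\,dx'.\tag{2.5}$$
Indeed, since $c^{U_1}\perp\nu$, both sides equal $\int_v^{v'}\langle c^{U_1}(v)-c^{U_1}(x'),(c^{U_2})'(x')\rangle\,dx'$.

For $g=c(v)^{-1}c(v')$ this gives
$$\begin{aligned}\Phi(g)&=4\sin^2\beta\iint_{v<x<x'<v'}\eta(x)\xi(x')\,\langle\nu(x),\nu(x')\rangle\,dx\,dx',\\ \Phi^*(g)&=4\sin^2\beta\iint_{v<x<x'<v'}\xi(x)\eta(x')\,\langle\nu(x),\nu(x')\rangle\,dx\,dx'.\end{aligned}\tag{2.6}$$
Since $|\nu'|\le2$, the factor $\langle\nu(x),\nu(x')\rangle$ is positive when $v'-v\le1/2$. Hence:

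> If $|v-v'|\le1/2$, then $c(v)^{-1}c(v')$ lies in $\mathcal T$ when the velocity lies in $\mathcal C$, and in $\mathcal S$ when the velocity lies in $\mathcal C'$.

Below, $m$ and $M$ denote positive constants that may change from line to line.

## 3. Crossings

Fix a sign $\varepsilon=\pm1$. Theorem A uses $\varepsilon=1$, and Theorem B also uses $\varepsilon=-1$.

**Lemma 3.1.** *Let $\mathcal C_0$ be a closed convex sector with $\mathcal C_0\setminus\{0\}$ in the interior of $\mathcal C'$. Let $W\in\mathcal C_0$ be a unit vector and let $r>0$. There is $\tau_0>0$ with the following property.*

*Suppose $\varepsilon A(s,s')=e^{\tau W}$ with $s,s'\ge1$ and $0<\tau\le\tau_0$. Let $K:[0,r]\to S^3$ be a unit-speed $C^1$ arc with velocity in $\mathcal C_0$ and $|K(0)-1|\le\tau^3$. Then $K(v)\in\varepsilon A$ for some $v>0$.*

*Proof.* For $\lambda\in[0,1]$ let $K_\lambda$ have velocity $u_\lambda=(1-\lambda)W+\lambda K^{-1}K'$. Let its initial point move along the shortest geodesic from $1$ to $K(0)$. We continue in $\lambda$ the solution $(s,s',v)$ of
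$$\varepsilon A(s,s')=K_\lambda(v),$$
starting with $v=\tau$ at $\lambda=0$.

Put $w=\int_0^vu_\lambda$. Then $w\in\mathcal C_0$ and $|w|\ge mv$. For $v\ge\tau^{3/2}$,
$$g:=K_\lambda(v)=1+w+O(v^2),\qquad g^{-1}\partial_\lambda K_\lambda(v)=\int_0^v\partial_\lambda u_\lambda+O(v^2).$$
By (2.2), the linearized equation is
$$-\dot s\,g^{-1}u(s)g+\dot s'\,u(s')-\dot v\,u_\lambda(v)=g^{-1}\partial_\lambda K_\lambda(v).$$

The vectors $u(s')$ and $u_\lambda(v)$ form a uniformly nondegenerate basis of the horizontal plane. Also $g^{-1}u(s)g=u(s)-2w\times u(s)+O(v^2)$, so for small $v$ its $Z$-component has absolute value at least $mv$. The right-hand side is $O(v)$, and its $Z$-component is $O(v^2)$.

Hence the linearized equation is uniquely solvable, with $|\dot s|+|\dot s'|+|\dot v|\le Mv$. This keeps $v$ in $[e^{-M}\tau,e^M\tau]$ and moves $s,s'$ by $O(\tau)$. If $\tau_0$ is small, the implicit function theorem continues the solution to $\lambda=1$. ∎

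**Definition.** We call $\varepsilon A$ *non-crossing* if there are a unit vector $W$ in the interior of $\mathcal C'$ and $\tau_0>0$ such that
$$\varepsilon A(s,s')\ne e^{\tau W}\qquad\text{whenever } s,s'\ge1,\ s\ne s',\ |\tau|\le\tau_0 .$$

By (2.1), the curve $\gamma=a^W$ has speed between two positive constants and unit tangent $-a^Z$. So it has bounded geodesic curvature. Also $\gamma(s)=\gamma(s')$ if and only if $A(s,s')\in e^{\mathbb RW}$. Thus non-crossing means that two different strands of $\gamma$ are disjoint wherever $a(s')$ is close to $\varepsilon a(s)$.

**Lemma 3.2.** *If $\varepsilon A$ is non-crossing, there is a neighbourhood $N$ of $1$ such that $\varepsilon A(s,s')\notin N\cap\mathcal S$ whenever $s,s'\ge2$ and $|s-s'|\ge1/2$. Consequently $\varepsilon A_2$ is disjoint from $N\cap\mathcal S^\circ$.*

*Proof.* Let $L(s)$ and $R(s)$ be the closed discs in $S^2$ with centres $a^X(s)$ and $-a^Y(s)$ whose boundaries pass through $\gamma(s)$. Their radii are constant and add up to $\pi-\beta$. They are tangent to $\gamma$ on opposite sides and meet only at $\gamma(s)$. Comparing distances between centres gives
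$$\varepsilon A(s,s')\in\mathcal S\iff L(s)\cap R(s')\ne\emptyset\ \text{ and }\ R(s)\cap L(s')\ne\emptyset .$$

The derivatives of $a^X$, $-a^Y$ and $\gamma$ are all nonpositive multiples of $a^Z$. By (2.5), the arc $\gamma([s-\frac12,s+\frac12])$ therefore misses the interiors of $L(s)$ and $R(s)$.

Take a stereographic chart centred at $\gamma(s)$, with first axis tangent to $\gamma$ and with $L(s)$ on the upper side. Let $Q$ be a small square of fixed size about the origin. Suppose $\varepsilon A(s,s')$ is close enough to $1$. Then the two strands of $\gamma$ near $s$ and $s'$, and the four boundary circles, cross $Q$ as graphs. In $Q$, each disc $L$ lies on or above its strand, and each disc $R$ lies on or below its strand.

The two strands are disjoint by non-crossing. Suppose the strand near $s'$ is the upper one. Then $L(s')$ and $R(s)$ do not meet in $Q$. If $N$ is small they do not meet outside $Q$ either, because $L(s')$ is close to $L(s)$ and $L(s)\cap R(s)=\{\gamma(s)\}$. In the opposite case $L(s)\cap R(s')=\emptyset$. This proves the first assertion.

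The second assertion follows, since pairs with $|s-s'|\le1/2$ give points of $\mathcal T$. ∎

## 4. Lassos

A *$T$-lasso* is a path from some point $g$ to $g^{-1}$ that avoids $\mathcal T\cup\varepsilon A_T$.

We call $\varepsilon A$ *recurrent* if $\varepsilon A(s_n,s_n')\to1$ for some $s_n\to\infty$ and $s_n'\ge s_n+1$. By compactness, $A$ itself is always recurrent.

The next proposition is the main step of the paper.

**Proposition 4.1.** *Suppose $\varepsilon A$ is non-crossing and recurrent. There is $\delta>0$ with the following property. Let $T\ge2$, and let $I\subset N_\delta$ be a compact segment of the $p$-axis or the $q$-axis centred at $1$, possibly $I=\{1\}$. Then some neighbourhood of $I$ contains no $T$-lasso.*

*Proof.* **Step 1: the return map.** Let $W,\gamma,N$ be as in Section 3, and put $E=Z\times W$. Then $\langle u,E\rangle>0$ on the convex hull $\mathcal K$ of the unit vectors of $\mathcal C$.

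The function $\rho(g)=-\langle gWg^{-1},Z\rangle$ has differential $2\langle\cdot,E\rangle$ at $1$. Choose $r<1/4$ so that the ball of radius $3r$ about $1$ lies in $N$, and so that on this ball the derivatives of $\rho$ in the directions $gu$ and $ug$, for $u\in\mathcal K$, lie between two positive constants.

Call $(s,s')$ *aligned* if $G=\varepsilon A(s,s')$ satisfies $|G-1|<r$ and $\rho(G)=0$. By (2.2), the aligned pairs locally form $C^1$ graphs $s'=\sigma(s)$ with $M^{-1}\le\sigma'\le M$.

To an aligned pair attach the arc
$$J(v)=\varepsilon A(s,s'+v),\qquad |v|\le r .$$
It satisfies $|\rho(J(v))|\ge m|v|$. So for small $\delta$ its endpoints lie outside $N_\delta$, and
$$J\text{ meets }N_\delta\ \Longrightarrow\ |G-1|\le M\delta.\tag{4.1}$$
Fix $\delta$ so that $M\delta$ is small compared with $r$, with $\tau_0$, and with the angles between $W$ and the edges of $\mathcal C'$.

Suppose, for a contradiction, that every neighbourhood of $I$ contains a $T$-lasso.

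**Step 2: linking.** Let $O\subset N_\delta$ be a neighbourhood of $I$ that is convex and centrally symmetric in the coordinates $(p,q,k)$. A $T$-lasso in $O$, followed by its pointwise inverse, is a loop $\ell\subset O$ avoiding $\mathcal T\cup\varepsilon A_T$.

An arc that misses $\ell$ and has its endpoints outside $N_\delta$ has a linking number with $\ell$, obtained by closing the arc outside $N_\delta$. This number is invariant under homotopies through such arcs. It is zero if the arc misses $O$.

*Claim: if $G$ is close enough to $1$, depending only on $\ell$, then $J$ has odd linking number with $\ell$.*

The arc $G^{-1}J(v)=A(s',s'+v)$ lies in $\mathcal T$, and $\ell$ has positive distance from $\mathcal T$. So a small left translation moves $J$ to this arc without meeting $\ell$.

Next interpolate the velocity linearly to the constant $X$, keeping the value $1$ at $v=0$. By §2.3 the arcs stay in $\mathcal T$. By the choice of $r$ and $\delta$, their endpoints stay outside $N_\delta$. We arrive at a segment of the $p$-axis.

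The linking number is now, up to sign, the winding number of the projection of $\ell$ to the $(q,k)$-plane. That projection is a path from a point to its negative, followed by the negative of this path. Its winding number is odd, which proves the claim.

**Step 3: trapping.** Fix one such loop $\ell$. By recurrence, after a small adjustment of $s'$, there is an aligned pair $(s_0,s_0')$ with $s_0\ge T+1$ and $s_0'\ge s_0+3/4$ to which the claim applies.

Continue its graph $\sigma$ forward, and write $G(s)$ and $J_s$ for the corresponding points and arcs. The arcs $J_s$ lie in $\varepsilon A_T$, so they miss $\ell$ and keep an odd linking number. Hence they all meet $N_\delta$. By (4.1), $\sigma$ extends to $[s_0,\infty)$, with $|G(s)-1|\le M\delta$.

By Lemma 3.2, the compact arc $J_{s_0}$ misses $\mathcal S$, which contains $I$. Choose a second neighbourhood $O'$ as in Step 2 that is disjoint from $J_{s_0}$, and a loop $\ell'$ in it. Then $J_{s_0}$, and hence every $J_s$, has linking number zero with $\ell'$. The claim for $\ell'$ gives
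$$\inf_{s\ge s_0}|G(s)-1|>0.\tag{4.2}$$

**Step 4: the pitch is bounded below.** Since $\rho(G)=0$, the vector $GWG^{-1}$ is horizontal. So
$$G(s)=e^{h(s)Z}e^{\tau(s)W},$$
where $h,\tau$ are small $C^1$ functions with bounded derivatives. Geometrically,
$$\gamma(\sigma(s))=\cos 2h(s)\;\gamma(s)+\sin 2h(s)\;a^E(s).\tag{4.3}$$

By (4.2) we have $\sigma(s)\ne s$, so $h$ never vanishes, by non-crossing. Differentiating $\sin2h=\langle\gamma\circ\sigma,a^E\rangle$ with (2.1) gives
$$h'=\sigma'\,\langle u\circ\sigma,E\rangle\sin2\tau .$$

Suppose $h(s_n)\to0$. Then $s_n\to\infty$, and by (4.2) the numbers $|\tau(s_n)|$ are bounded below for large $n$. So $|h'|$ is bounded below on intervals of fixed length centred at $s_n$. This forces $h$ to vanish, which is impossible. Hence $\inf|h|>0$.

**Step 5: the sphere is too small.** For $s\ge s_0$ and $0\le\lambda\le1$ put
$$U=\cos(2\lambda h(s))\,W+\sin(2\lambda h(s))\,E,\qquad P(s,\lambda)=a(s)\,U\,a(s)^{-1}.$$
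Then
$$a^{-1}(dP)\,a=-2\langle u,Z\times U\rangle\,Z\,ds+2(h\,d\lambda+\lambda h'\,ds)\,Z\times U .$$
The vector $Z\times U$ is close to $E$, the function $|h|$ is bounded below, and $h'$ is bounded. So $P$ is an immersion with $|dP|\ge m(|ds|+|d\lambda|)$. By (4.3), $P(s,1)=P(\sigma(s),0)$.

Since $\sigma$ maps $[s_0,\infty)$ into itself, we can define
$$F(s,n+\lambda)=P(\sigma^n(s),\lambda),\qquad n=0,1,2,\dots$$
This map is continuous. On each closed strip it is a $C^1$ immersion, and the sign of its Jacobian is the same on all strips. So it is a local homeomorphism $(s_0,\infty)\times(0,\infty)\to S^2$. Give its domain the smooth structure and the metric of curvature $1$ pulled back by $F$.

In the region $y\le n$ of the $(s,y)$-plane, the length element is at least $m(M^{-n}|ds|+|dy|)$. Choosing first the height and then the width, we find a compact rectangle whose centre is at distance greater than $\pi$ from its boundary. A shortest path from the centre to the boundary is a minimizing geodesic of length greater than $\pi$. This is impossible in curvature $1$. ∎

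We now construct lassos. Consider a limit curve with velocity $\xi X\pm\eta Y$, where $\xi,\eta\ge0$. It has an *$XY$-switch* at $v$ if
$$\iint_{v-r<x<x'<v+r}\xi(x)\eta(x')\,dx\,dx'>0\qquad\text{for every }r>0 .$$
A *$YX$-switch* is defined by exchanging $\xi$ and $\eta$.

**Lemma 4.2.** *Suppose that $\varepsilon A$ and $B$ are non-crossing, and that $B(t,t')\notin\varepsilon A$ for $t\ne t'$. If some limit curve of $b$ has switches of both kinds, then every neighbourhood of $1$ contains a $2$-lasso.*

*Proof.* Let $N_\delta$ be so small that Lemma 3.2 applies in it to both $\varepsilon A$ and $B$. Let $c=\lim b(t_n+\cdot)$ have switches of the two kinds at $v_1,v_2\in[-L+1,L-1]$. For small $r>0$ put
$$\Delta=\{(v,v')\in[-L,L]^2:\ |v-v'|\le2r\}.$$

The map $c(v)^{-1}c(v')$ has three properties on $\Delta$:

1. Its values lie in $N_\delta$.
2. On the edge $v'-v=\pm2r$ it has $\pm(p-q)>0$.
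3. Each of these two edges contains a point where $\Phi<0$ and a point where $\Phi^*<0$.

Property 2 holds because $p-q=\int_v^{v'}(\xi+\eta)+O(r^2)$. Property 3 follows from (2.6) and the two switches.

For $n'\gg n\gg1$, the map $G(v,v')=B(t_n+v,t_{n'}+v')$ is uniformly close to this map, so it has the same three properties. It avoids $\varepsilon A$ by hypothesis. It avoids $\mathcal T$ by the symmetric version of Lemma 3.2.

Thus each of the two edges is covered by the nonempty open sets $\{\Phi\circ G<0\}$ and $\{\Phi^*\circ G<0\}$. By connectedness these sets intersect. Hence the path-connected set $G(\Delta)$ meets both components of $\mathcal S^\circ\cap N_\delta$.

These components are exchanged by inversion and avoid $\mathcal T\cup\varepsilon A_2$. So their union with $G(\Delta)$ contains a $2$-lasso. ∎

## 5. Proof of Theorem A

We show that $f$ is not injective even on the quadrant $s,t\ge0$. Suppose it is. By (2.3),
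$$A(s,s')=B(t,t')\quad\text{only if } s=s'\text{ and }t=t'.\tag{5.1}$$

In particular, neither curve is a great circle on $[0,\infty)$. So the velocity of $b$ at some $t_0>0$ is a vector $W$ interior to $\mathcal C'$. Apply Lemma 3.1 to $K(v)=B(t_0,t_0+v)$, exchanging $s$ and $s'$ if $\tau<0$. Together with (5.1), it shows that $A$ is non-crossing. By symmetry, so is $B$.

By Proposition 4.1, Lemma 4.2 and symmetry, no limit curve of $a$ or $b$ has switches of both kinds. If the mean curvature is bounded, this is already a contradiction, since then $\xi,\eta>0$ along every limit curve. In general two more steps are needed.

Suppose a limit curve has no $XY$-switch. Near each point it then consists of an arc with $\xi=0$ followed by an arc with $\eta=0$, either of which may be absent. So the same description holds on all of $\mathbb R$. The case with no $YX$-switch is analogous.

Thus every limit curve is the union of two half-lines, each winding monotonically around a great circle $g\,e^{\mathbb RU}$ with $U\in\{X,Y\}$. We then say that the direction $U$ *occurs* for $a$, or for $b$.

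**Step 1: no direction occurs for both curves.** Suppose $U$ does. Let $c_1=\lim a(s_n+\cdot)$ and $c_2=\lim b(t_n+\cdot)$ wind around $g_1e^{\mathbb RU}$ and $g_2e^{\mathbb RU}$ on half-lines.

Put $\chi(g)=\langle U,gUg^{-1}\rangle$. Its level sets with $|\chi|<1$ are Clifford tori. Each is one orbit of the action $g\mapsto e^{\theta U}ge^{\theta'U}$, which is locally free there.

The functions
$$\chi_1(s)=\chi(g_1^{-1}a(s)),\qquad \chi_2(t)=\chi(b(t)^{-1}g_2)$$
have supremum $1$ on $(0,\infty)$. Neither is constant, since neither curve is a great circle. So there are $s_*,t_*>0$ with
$$\chi_1(s_*)=\chi_2(t_*)\in(-1,1),\qquad \chi_1'(s_*)\ne0 .$$

It follows that the map
$$(s,v,v')\longmapsto c_1(v)^{-1}\,a(s)\,c_2(v')^{-1}$$
takes the value $b(t_*)^{-1}$ at some point $(s_*,v,v')$, and is a local homeomorphism there. By stability of the degree, for large $n$ the equation
$$a(s_n+v)^{-1}\,a(s)\,b(t_n+v')^{-1}=b(t_*)^{-1}$$
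has a solution near that point. This says $f(s,t_n+v')=f(s_n+v,t_*)$, contradicting injectivity.

**Step 2: the remaining case.** Now every limit curve of $a$ is a great circle of direction $U$, and every limit curve of $b$ is one of direction $U'$, where $\{U,U'\}=\{X,Y\}$. For small $r>0$ put
$$g_*=e^{rU'},\qquad I=\{e^{\theta U'}:|\theta|\le r\}.$$

We claim that $g_*\notin\overline{A_T}$ for some $T\ge 2$. Otherwise $A(s_n,s_n')\to g_*$ with $s_n,s_n'\to\infty$. Passing to limit curves at $s_n$ and at $s_n'$ gives $e^{\theta U}g_*e^{\theta'U}\in\overline{A_2}$ for all $\theta,\theta'$. But the point
$$e^{-rU}e^{rU'}e^{-rU}=1-2rU+rU'+O(r^2)$$
has $Z$-component exactly zero, and it has $pq<0$. It therefore lies in the open set $\mathcal S^\circ$, close to $1$. This contradicts Lemma 3.2 and proves the claim. Fix such a $T$.

Let $O$ be any neighbourhood of $I$. By (2.4), the functions $\Phi,\Phi^*$ vanish at $g_*$ and have independent differentials there. So $g_*$ has a neighbourhood $O_*\subset O$, disjoint from $A_T$, such that $O_*\setminus\mathcal T$ is path-connected.

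Take a limit curve $\lim b(t_n+\cdot)$. For $n'\gg n\gg1$, a suitable arc $v\mapsto B(t_n,t_{n'}+v)$ is uniformly close to a parametrization of $I$. It runs in $O$ from a point $g_-$ to a point $g_+$, where both $g_+$ and $g_-^{-1}$ lie in $O_*$. It avoids $A$ by (5.1), and it avoids $\mathcal T$ by Lemma 3.2 for $B$.

Join $g_+$ to $g_-^{-1}$ inside $O_*\setminus\mathcal T$. This produces a $T$-lasso in $O$, contradicting Proposition 4.1. The first assertion of Theorem A is proved.

**Complete embedded surfaces.** We follow the periodicity argument of [K1]. Let $\Sigma$ be a complete flat surface with an injective isometric immersion, and let $f$ be the lift to its universal cover. By the first assertion there is a nontrivial deck transformation.

Any deck transformation $D$ permutes the asymptotic fields $\pm\partial_s,\pm\partial_t$. Left translation of the unit normal to $1$ gives $b\,i\,b^{-1}$, which is constant along $s$-curves but not along $t$-curves. So $D$ preserves each family, and $D(s,t)=(\pm s+s_0,\pm t+t_0)$.

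By (2.3), $A(s,\pm s+s_0)=B(t,\pm t+t_0)$ is a constant $g$. A minus sign is impossible: for instance, $A(s,s_0-s)$ has nonzero derivative at $s=s_0/2$. So $D$ is a translation, and
$$a(s+s_0)=a(s)g,\qquad b(t+t_0)=b(t)g .$$

Conjugation by $g^{-1}$ takes the two velocities at $(s,t)$ to those at $D(s,t)$. It therefore preserves the horizontal plane and its orientation. It also preserves the range of the velocity of $a$, which is a proper arc of the unit circle. So it is the identity, and $g=\pm1$.

Hence $\Sigma$ is a cylinder or a torus, and $a$ or $b$ is periodic. The corresponding asymptotic curves are all closed. ∎

## 6. Proof of Theorem B

We pass to the universal cover, so that $f=ab^{-1}$ as before.

### 6.1 An obstruction from closed curves

Fix a horizontal unit vector $V$. A *lift* of a regular $C^1$ curve $\gamma$ in $S^2$ is a continuous curve $c$ in $S^3$ with $c^V=\gamma$ and $c^Z=\gamma'/|\gamma'|$. If $V$ is interior to $\mathcal C$, then by (2.1) the curve $b^V$ has speed bounded below and $b$ is a lift of it.

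We use a standard consequence of Whitney's formula (see [EKU, §2.3]). Call a closed regular curve in $S^2$ *generic* if its only self-intersections are transverse double points. A generic curve has closed lifts if and only if it has an odd number of double points.

**Lemma 6.1.** *Let $c$ be a closed lift of a closed regular $C^1$ curve $\gamma$, and put $D(t,t')=c(t)^{-1}c(t')$.*

(a) *Every path from $-1$ to $-V$ meets the image of $D$.*

(b) *If $c$ is simple and $\theta>0$ is small, every path from $-1$ to $e^{\theta V}$ meets the image of $D$.*

*Proof.* Avoiding a given path is preserved by $C^1$-small perturbations of $\gamma$. So we may assume that $\gamma$ is smooth and generic. The velocity $u$ of $c$ is then horizontal, and $u\times V$ is a positive multiple of $Z$.

The intersection number of a path with the torus map $D$ depends only on the endpoints of the path, since $S^3$ is simply connected. We compute it along the circle $e^{\mathbb RV}$. Away from $1$, the intersections with this circle are the ordered pairs $t\ne t'$ with $\gamma(t)=\gamma(t')$. At such a point $g=\pm e^{\tau V}$, the sign of the intersection is that of
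$$\det\big(-g^{-1}u(t)g,\ u(t'),\ V\big)=-\sin2\tau\;\langle u(t)\times V,Z\rangle\,\langle u(t')\times V,Z\rangle .$$

(a) All intersections with the arc $\{-e^{\tau V}:0<\tau<\pi/2\}$ have the same sign. It remains to find one.

The curve $\gamma$ has a double point, so it contains a simple loop $\gamma|_{[t,t']}$. Rounding the corner of this loop gives a simple closed regular curve, whose lift is not closed. At the corner the tangent turns through a nonzero angle of absolute value less than $\pi$. Hence $D(t,t')=-e^{\tau V}$ with $0<|\tau|<\pi/2$. Exchanging $t$ and $t'$ if necessary makes $\tau$ positive.

(b) Each double point gives exactly one ordered pair with $D=e^{\tau V}$ and $0<\tau<\pi$. The original $c$ is simple and the original $\gamma$ is an immersion. So these values of $\tau$ have a positive lower bound, uniformly over small perturbations. For $\theta$ below this bound, the arc $\{e^{\tau V}:\theta\le\tau\le\pi\}$ has an odd number of intersections. ∎

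Let $\Omega$ be the set of limit points of $b(t)$ as $t\to\infty$. It is nonempty, compact and connected.

**Lemma 6.2.** *Let $V$ be a unit vector interior to $\mathcal C$, and let $\kappa$ be a path from $1$ to $V$ disjoint from $-B$. Then for every $g\in\Omega$, the set $-g(\kappa\cup\kappa^{-1})$ meets $\Omega$.*

*Proof.* Suppose not. Then there are a neighbourhood $O$ of $g$ and a number $T$ such that $-O(\kappa\cup\kappa^{-1})$ misses $O\cup b([T,\infty))$.

Fix a small $r>0$. Choose $t_0\ge T$ and $t_1\ge t_0+1$ with $b(t_0)$ and $b(t_1)$ very close to $g$. On $[t_0,t_0+r]$ replace $\gamma=b^V$ by $R\gamma R^{-1}$. Here $R(t)\in S^3$ runs from $b(t_1)b(t_0)^{-1}$ to $1$, is constant near both ends, and is $C^1$-close to $1$.

This turns $\gamma|_{[t_0,t_1]}$ into a closed regular curve, which is $C^1$ in arclength. It has a closed lift consisting of $b([t_0+r,t_1])$ and an arc in $O$. The corresponding map $D$ misses $-\kappa$, contradicting Lemma 6.1(a). ∎

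### 6.2 A half-turn

**Lemma 6.3.** *Suppose that $\beta\le\pi/2$, that the velocity of $a$ is always interior to $\mathcal C$, and that $-A$ is not recurrent. Then $A$ contains a path $\kappa$ from $1$ to a unit vector $V$ interior to $\mathcal C$. Every point of $\kappa$ other than its endpoints has nonzero real part and nonzero horizontal part.*

*Proof.* Fix $s$, and follow $A(s,s')$ for $s'\ge s$ while its real part is positive. By (2.2), the vector $\mathbf v=pX+qY+kX\times Y$ satisfies
$$\mathbf v'=u+\mathbf v\times u+\langle\mathbf v,u\rangle\mathbf v,\qquad u=\xi X+\eta Y .$$
With $z_\pm=pq\pm k$, this becomes
$$\begin{aligned}p'&=\xi+\langle u,X\rangle p^2+\langle u,Y\rangle z_-,&\qquad z_-'&=2qp',\\ q'&=\eta+\langle u,Y\rangle q^2+\langle u,X\rangle z_+,& z_+'&=2pq'.\end{aligned}$$

Since $\beta\le\pi/2$, we have $\langle u,X\rangle\ge\xi>0$ and $\langle u,Y\rangle\ge\eta>0$. So this is a polynomial system with nonnegative coefficients and zero initial values. Hence $z_\pm\ge0$, and $p,q$ are positive and increasing for $s'>s$. Moreover
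$$(\arctan p+\arctan q)'\ge\xi+\eta\ge1 .$$
Thus $\operatorname{Re}A(s,s')$ has a first zero $s'=\sigma(s)$. Write
$$H(s)=A(s,\sigma(s))=w+hZ\in S^2,\qquad w\in\mathcal C .$$

We have $w\ne0$. Otherwise $H=\pm Z$, and the horizontal part of $A(s,\sigma(s)-x)$ would be $\mp x\,Z\times u+o(x)$. Then $\mathcal C$ would contain a nonzero vector orthogonal to $u$, which is impossible.

It follows that, at $(s,\sigma(s))$,
$$\partial_{s'}\operatorname{Re}A=-\langle w,u(s')\rangle<0,\qquad \partial_s\operatorname{Re}A=\langle w,u(s)\rangle>0 .$$
So $\sigma$ is $C^1$ and increasing. By (2.2),
$$w'=h\,Z\times\big(u(s)+\sigma'(s)\,u(\sigma(s))\big).$$

Suppose $h$ never vanishes. Then $w'$ stays in a fixed sector of angle $\beta<\pi$. Since $w$ is bounded, it converges as $s\to\infty$. So $H$ converges to some $H_\infty\in S^2$, and
$$A\big(s,\sigma(\sigma(s))\big)=H(s)H(\sigma(s))\longrightarrow H_\infty^2=-1 .$$
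Then $-A$ is recurrent, contrary to assumption.

So $V=H(s)$ is horizontal for some $s$. Take $\kappa=A(s,\cdot)$ on $[s,\sigma(s)]$.

It remains to show that $V\ne X,Y$. As $x\to0^+$, the point $A(s,\sigma(s)-x)$ has real part $x\langle V,u\rangle+o(x)$ and horizontal part $V+o(x)$. If $V=X$, this gives $q\to0$, although $q$ is positive and increasing. Similarly $V\neq Y$. ∎

### 6.3 The diameter is $\pi$

Suppose the diameter is less than $\pi$. By (2.3), the sets $A$ and $-B$ are a positive distance apart. By symmetry we may assume $\beta\le\pi/2$.

Move $\alpha_1$ towards the midpoint of $[\theta_0,\theta_1]$ by the fraction $\delta e^{-s}$. The new curve $\tilde a$, with $\tilde a(0)=a(0)$, has velocity $\tilde u$ interior to $\mathcal C$. Since $(\tilde aa^{-1})'=\tilde a(\tilde u-u)a^{-1}$, it stays within $O(\delta)$ of $a$ on $[0,\infty)$. For small $\delta$, we may therefore replace $a$ by $\tilde a$ and keep $A$ and $-B$ a positive distance apart.

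Since $1\in B$, the map $-A$ is not recurrent. Lemma 6.3 gives a path $\kappa\subset A$. By Lemma 6.2, this path meets $-\overline B$, a contradiction.

### 6.4 The diameter is attained

Now assume that the mean curvature is bounded, and suppose that $f$ has no antipodal pair. Then $A\cap(-B)=\emptyset$. The velocities of $a$ and $b$ lie in compact subsets of the interiors of $\mathcal C$ and $\mathcal C'$.

**Case 1: $-A$ or $-B$ is recurrent.** By symmetry, assume $-A(s_n,s_n')\to1$ with $s_n,s_n'\to\infty$. Lemma 3.1, applied to $K(v)=B(0,v)$, shows that $-A$ is non-crossing.

Suppose first that $b$ is injective on $[0,\infty)$. Apply the symmetric version of Lemma 3.1 to the arcs $K(v)=-A(s_n,s_n'+v)$, whose initial points tend to $1$. It shows that $B$ is non-crossing. Every limit curve of $b$ has switches of both kinds. So Lemma 4.2 contradicts Proposition 4.1, with $\varepsilon=-1$.

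Suppose instead that $b$ is not injective. Then it contains a simple closed subarc $c$. Choose a unit vector $V$ interior to $\mathcal C$, so that $c$ is a closed lift of $c^V$. The image of the map $D$ of Lemma 6.1 lies in $B$. Near $1$ it lies in $\mathcal S$, by §2.3 and the simplicity of $c$.

So for small $\delta$, the image of $D$ misses the component $\mathcal T^+$ of $\mathcal T^\circ\cap N_\delta$ with $p,q>0$. This component contains $e^{\theta V}$ for small $\theta>0$. By (2.6), it also contains $-A(s_n,s_n'+r)$ for small fixed $r>0$ and large $n$.

Hence $(-A)\cup\mathcal T^+$ contains a path from $-1$ to $e^{\theta V}$ that misses the image of $D$. This contradicts Lemma 6.1(b).

**Case 2: neither $-A$ nor $-B$ is recurrent.** By symmetry assume $\beta\le\pi/2$. Take $\kappa$ and $V$ from Lemma 6.3.

We first show that no point $x$ of $\kappa$ other than its endpoints lies in $-\overline B$. Suppose $x=A(s,s')$ and $-B(t_n,t_n')\to x$. By (2.3), the distance between $f(s,t_n)$ and $-f(s',t_n')$ tends to $0$. The angle between the normals at these points tends to the angle between $Z$ and $xZx^{-1}$. This angle is neither $0$ nor $\pi$, because $x$ has nonzero real and horizontal parts.

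The second fundamental form is bounded, since its trace is bounded and its determinant is $-1$. So near these points, $f$ and $-f$ contain graphs of a fixed size with uniform $C^2$ bounds. Two such graphs intersect if their centres are close enough and their tangent planes make a definite angle. This gives an antipodal pair, contrary to assumption.

Next, $\Omega\cap(-\Omega)=\emptyset$, because $-B$ is not recurrent. So the closed sets
$$\Omega_\pm=\{g\in\Omega:\ \pm gV\in\Omega\}$$
are disjoint. Since $V^2=-1$, right multiplication by $V$ is a bijection from $\Omega_+$ to $\Omega_-$. Thus they are both empty or both nonempty, and they cannot cover the connected set $\Omega$.

Choose $g\in\Omega\setminus(\Omega_+\cup\Omega_-)$. Then $-g$ and $\pm gV$ are not in $\Omega$. The other points of $-g(\kappa\cup\kappa^{-1})$ are not in $\Omega$ either, since $g^{-1}\Omega\subset\overline B$. This contradicts Lemma 6.2 and completes the proof of Theorem B. ∎
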